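\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\meas}{meas}
\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fB}{\mathfrak{B}}

\begin{document}

\title[Two cubes and two fourth powers]{Almost all integers are sums of two cubes and two fourth powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that almost all positive integers are the sum of two positive cubes and two positive fourth powers. Consequently, every large integer is the sum of four cubes and four fourth powers. The same method shows that almost all positive integers are the sum of three cubes and a $k$th power for $k=7$ and $k=8$, beyond the range $k\le 6$ reached in \cite{BW01}.
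\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
If the reciprocals of the exponents $k_0,\dots,k_r\ge2$ sum to more than $1$, then almost every integer satisfying the necessary congruence conditions is expected to have the form $x_0^{k_0}+\dots+x_r^{k_r}$. With three summands one of them must be a square, and this case was treated by Davenport and Heilbronn \cite{DH}, Roth \cite{Roth} and Vaughan \cite{V80}. Without a square, at least four summands are needed, and much less is known. As far as we are aware, every case settled so far consists of three cubes and one further power of degree at most six.

\subsection{Main results}
We settle the first case with fewer than three cubes.

\begin{thm}\label{thm:main}
Let $B>0$. All but $O_B(X(\log X)^{-B})$ positive integers $n\le X$ can be written as
\[
n=x_0^3+x_1^3+x_2^4+x_3^4
\]
with positive integers $x_0,x_1,x_2,x_3$.
\end{thm}

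For large $n$, the theorem provides an integer $n'<n$ such that both $n'$ and $n-n'$ have this form. This gives the following.

\begin{cor}
Every sufficiently large integer is the sum of four positive cubes and four positive fourth powers.
\end{cor}

To our knowledge, five fourth powers were previously required. See \cite{Br88} and \cite{BW00} for earlier work on sums of cubes and fourth powers.

\subsection{Results for three cubes and a higher power}
Almost all positive integers are the sum of three cubes and a $k$th power when $k=3$ by Davenport \cite{Dav}, when $k=4$ by Br\"udern \cite{Br88}, when $k=5$ by Lu \cite{Lu}, and when $k=6$ by Br\"udern and Wooley \cite{BW01}. Our method gives the next two cases.

\begin{thm}\label{thm:three}
Let $k\in\{7,8\}$ and $B>0$. All but $O_B(X(\log X)^{-B})$ positive integers $n\le X$ are the sum of three positive cubes and the $k$th power of a positive integer.
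\end{thm}

\subsection{Organisation of the proof}
In Section \ref{sec:method}, we reduce both theorems to a bound for the mean square of a product of four Weyl sums on the minor arcs, Proposition \ref{prop:minor}. This is proved in Section \ref{sec:minor}. We tilt Lebesgue measure by the square of one cubic Weyl sum, and estimate the level sets of the other three sums in the tilted measure. This step rests on Vaughan's $p$-adic iteration \cite{V86,V89}.

The decisive input is Proposition \ref{prop:diag}. For cubic Weyl sums over products of small primes, it gives essentially square-root cancellation in every moment of order less than $1+\sqrt{17}=5.123\ldots$. By comparison, Wooley's method for fractional moments \cite{W95,W15} bounds the fifth moment of a smooth cubic Weyl sum of length $Q$ by $Q^{2.5879}$. We treat each level set separately, and let the number of primes removed from the variable depend on the level. Choosing a truncation according to the level is familiar from Soundararajan's work on the zeta function \cite{Sound}. The closest earlier argument is that of Chow and Dietmann \cite{CD}, who ran an adaptive iteration on the measures of level sets to prove $G(k)\ll k$. They bound the number of very large values in a single fibre of the map $\alpha\mapsto v^k\alpha$. We need values just above square-root size, and use a mean square over all the fibres instead. In Proposition \ref{prop:diag}, the treatment of common factors follows theirs.

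Appendix \ref{app:diff} bounds an auxiliary exponential sum, and Appendix \ref{app:major} contains the major arc estimates.

\subsection{Notation}
Let $P$ be a large integer, and put $N=P^3$ and $L=\log N$. We write $e(x)=e^{2\pi ix}$, $\|x\|$ for the distance from $x$ to the nearest integer, and $d(n)$ for the divisor function. Integrals without limits, and measures of sets, are taken over $\mathbb R/\mathbb Z$.

We fix a small $\eta>0$, and then an integer $J\ge100$ which is large in terms of $\eta$. Statements involving $\varepsilon$ hold for every $\varepsilon>0$. Implied constants may depend on $\eta$, $J$ and $\varepsilon$, except that the constant in $O(\eta)$ is always absolute.

For $X\ge1$, define the height of $\alpha$ by
\[
\hgt_X(\alpha)=\min_{q\ge1}\big(q+X\|q\alpha\|\big).
\]
Write $T=\hgt_X(\alpha)$. Dirichlet's theorem gives $T\le2\sqrt X$, and also gives coprime $a,q$ with $q\le 2X/T$ and $|q\alpha-a|\le T/(2X)$. By the definition of $T$, we then have
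\begin{equation}\label{eq:dirichlet}
T/2\le q\le 2X/T,\qquad |\alpha-a/q|\le q^{-2}.
\end{equation}
The usual estimate for sums of reciprocals (see \cite[Chapter 2]{V97}) therefore takes the form
\begin{equation}\label{eq:min}
\sum_{0\le l\le U}\min\big(V,\|l\alpha\|^{-1}\big)\ll\Big(\frac{X}{\hgt_X(\alpha)}+U+V\Big)\log 2X\qquad (U,V\ge1,\ UV\ll X).
\end{equation}

\section{Method of Proof}\label{sec:method}

\subsection{The Weyl sums and their restrictions}
For $k\in\{3,4,7,8\}$, define $m$ and $\nu$ by the table below, and put $\kappa=1/k-m$ and $\theta=1/3-km$.
\[
\begin{array}{ccccc}
\toprule
k&m&\kappa&\theta&\nu\\
\midrule
3&1/21&2/7&4/21&1\\
4&1/27&23/108&5/27&2\\
7&1/45&38/315&8/45&2\\
8&1/49&41/392&25/147&2\\
\bottomrule
\end{array}
\]
Suppressing the dependence on $k$, we set
\[
M=N^m,\qquad Q=N^\kappa,\qquad Y=MQ=N^{1/k},\qquad H=N^\theta=P/M^k,\qquad R=Q^{1/J}.
\]
In each case,
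\begin{equation}\label{eq:sizes}
P\le M^{2k+1},\qquad M^4\le H,\qquad M^{2k+6}\le H^3.
\end{equation}

Let $\cP_0$ be the set of primes in $(M/2,M]$. For $1\le j\le J$, let $\cP_j$ be the set of primes in $(2^{-j-1}R,2^{-j}R]$. These sets are disjoint. For $S\subset\{1,\dots,J\}$, put
\[
\cD_S=\Big\{\prod_{j\in S}p_j:\ p_j\in\cP_j\Big\},\qquad f_S(\alpha)=\sum_{u\in\cD_S}e(\alpha u^k).
\]
The elements of $\cD_S$ are at most $R^{|S|}$, and are $\gg R^{|S|}$. We write $f$ for $f_{\{1,\dots,J\}}$, and define
\[
g_k(\alpha)=\sum_{p\in\cP_0}f(p^k\alpha),\qquad F(\alpha)=\sum_{P_0<x\le2P}e(\alpha x^3),\qquad P_0=\lfloor2^{-J^2}P\rfloor.
\]
Thus $g_k$ is a sum of $e(\alpha y^k)$ over $\gg YL^{-J-1}$ distinct integers $y\in(2^{-J^2}Y,Y/2]$.

Let $(k_1,k_2,k_3)$ be one of $(3,4,4)$, $(3,3,7)$ and $(3,3,8)$, and put
\[
G=g_{k_1}g_{k_2}g_{k_3},\qquad \sigma=\frac13+\frac1{k_1}+\frac1{k_2}+\frac1{k_3}.
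\]
Then $\sigma-1$ equals $1/6$, $1/7$ and $1/8$ respectively.

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:three}}
The main estimate is the following.

\begin{prop}\label{prop:minor}
If $\eta$ is sufficiently small, there are constants $c,C>0$ such that, for $1\le W\le P$,
\[
\int_{\hgt_N(\alpha)>W}|F(\alpha)G(\alpha)|^2\rd\alpha\ll N^{2\sigma-1}L^CW^{-c}.
\]
\end{prop}

Take $W=L^A$ for a constant $A$. Let $\fM$ be the union of the arcs $|\alpha-a/q|\le W/N$ with $q\le W$ and $(a,q)=1$. The next proposition is proved in Appendix \ref{app:major}.

\begin{prop}\label{prop:major}
Let $A$ be large in terms of $B$. If $3N<n\le6N$ and $d(n)\le L^{B+1}$, then
\[
\int_{\fM}F(\alpha)G(\alpha)e(-n\alpha)\rd\alpha\gg N^{\sigma-1}L^{-3J-B-4}.
\]
\end{prop}

All but $O(NL^{-B})$ integers $n\in(3N,6N]$ satisfy $d(n)\le L^{B+1}$. If such an $n$ has no representation, then the integral of $FGe(-n\alpha)$ over the whole circle vanishes. The integral over the complement of $\fM$ then has modulus $\gg N^{\sigma-1}L^{-3J-B-4}$. On this complement, $\hgt_N(\alpha)>W$. By Bessel's inequality and Proposition \ref{prop:minor}, the number of such $n$ is
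\[
\ll NL^{C+6J+2B+8-cA},
\]
which is $O(NL^{-B})$ for large $A$. Covering the large integers up to $X$ by intervals $(3P^3,6P^3]$ with $P$ growing geometrically proves both theorems.

\section{Proof of Proposition \ref{prop:minor}}\label{sec:minor}
We first bound the moments of $f$, then the level sets of $g_k$, and finally combine these bounds.

\subsection{Moments of the short sums}
We use Vaughan's efficient differencing in the following form, which allows an arbitrary non-negative weight.

\begin{lem}\label{lem:fibre}
Let $\cX$ be a finite set of integers, let $l\ge1$, and let $v$ be odd and squarefree with $\omega$ prime factors. Put
\[
E_v(\beta)=\sum_{\substack{x,x'\in\cX,\ x\ne x'\\ x\equiv x'\ (\mathrm{mod}\ v^k)}}e\Big(\beta\,\frac{x^l-x'^l}{v^k}\Big).
\]
For any bounded measurable function $b\ge0$ on $\mathbb R/\mathbb Z$,
\[
\int\Big|\sum_{\substack{x\in\cX\\(x,v)=1}}e(\alpha x^l)\Big|^2b(v^k\alpha)\rd\alpha\le l^{\omega}\int\big(|\cX|+E_v(\beta)\big)b(\beta)\rd\beta.
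\]
\end{lem}

\begin{proof}
The factor $b(v^k\alpha)$ is invariant under the shifts $\alpha\mapsto\alpha+j/v^k$. Averaging the other factor over these shifts gives
\[
\sum_{c\bmod v^k}\Big|\sum_{\substack{x\in\cX,\ (x,v)=1\\ x^l\equiv c\ (\mathrm{mod}\ v^k)}}e(\alpha x^l)\Big|^2
\le l^\omega\sum_{r\bmod v^k}\Big|\sum_{\substack{x\in\cX\\ x\equiv r\ (\mathrm{mod}\ v^k)}}e(\alpha x^l)\Big|^2,
\]
by Cauchy--Schwarz, since a unit has at most $l^\omega$ roots of order $l$ modulo $v^k$. The last sum over $r$ equals $|\cX|+E_v(v^k\alpha)$, and $\alpha\mapsto v^k\alpha$ preserves measure.
\end{proof}

\begin{prop}\label{prop:diag}
Let $k\in\{3,4,8\}$ and $0<s<a_k$, where $a_k=\frac12(1+\sqrt{4k+5})$. There is a constant $C=C(k,s)$, independent of $J$, such that
\[
\int|f(\alpha)|^{2s}\rd\alpha\ll Q^{s+C/J}.
\]
\end{prop}

\begin{proof}
Call $a\ge2$ a \emph{tail exponent} if there is $C\ge0$, independent of $J$, such that
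\begin{equation}\label{eq:tail}
\meas\{\alpha:|f_S(\alpha)|^2\ge ZR^{|S|}\}\ll R^CZ^{-a}\qquad\text{for all $S$ and all $Z>0$.}
\end{equation}
Hua's bound $\int|f_S|^4\ll R^{2|S|+\varepsilon}$ shows that $2$ is a tail exponent. We prove that if $a$ is a tail exponent with constant $C$, then so is
\[
a'=1+\frac{(k+1)a}{a+k+1},
\]
with constant $C'=C+k+1$. The map $a\mapsto a'$ is increasing, has the fixed point $a_k$, and satisfies $a'>a$ on $[2,a_k)$. Its iterates starting from $2$ therefore tend to $a_k$. Integrating \eqref{eq:tail} for some $a>s$ then gives the proposition.

We prove \eqref{eq:tail} for $a'$ by induction on $|S|$. Put $X=R^{|S|}$ and $\lambda^2=ZX$. The bound is trivial unless $1<Z\le X$, and this settles the case $S=\emptyset$. Put $V_0=Z^{a/(a+k+1)}$, so that
\begin{equation}\label{eq:balance}
(V_0/Z)^a=V_0^{-k-1}=Z^{1-a'}.
\end{equation}
Choose $I\subset S$ such that $V=R^{|I|}$ satisfies $V_0/R<V\le V_0$. For $v\in\cD_I$, let $f_S^{(v)}$ be the part of $f_S$ with $(u,v)=1$. We split the set where $|f_S|\ge\lambda$ into two parts.

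Suppose first that $|f_S^{(v)}(\alpha)|<\lambda/2$ for some $v\in\cD_I$. By inclusion--exclusion, there are a non-empty $I'\subset I$ and $d\in\cD_{I'}$ such that $|f_{S\setminus I'}(d^k\alpha)|\ge2^{-J-1}\lambda$. By the inductive hypothesis and a union bound over $d$, these $\alpha$ have measure
\[
\ll\sum_{I'}R^{|I'|}R^{C'}\big(ZR^{|I'|}\big)^{-a'}\ll R^{C'}Z^{-a'}.
\]

Let $\Omega$ be the remaining part. Put $b(\beta)=|f_{S\setminus I}(\beta)|$ if this is at least $\lambda/(2V)$, and $b(\beta)=0$ otherwise. Since $f_S(\alpha)=\sum_{v\in\cD_I}f_{S\setminus I}(v^k\alpha)$ and $|\cD_I|\le V$, we have $\sum_vb(v^k\alpha)\ge\lambda/2$ on $\Omega$. Lemma \ref{lem:fibre}, with $\cX=\cD_S$ and $l=k$, gives
\begin{equation}\label{eq:step}
\lambda^3\meas\Omega\ll\sum_{v\in\cD_I}\int|f_S^{(v)}(\alpha)|^2b(v^k\alpha)\rd\alpha\ll VX\|b\|_1+\Big\|\sum_{v\in\cD_I}E_v\Big\|_2\|b\|_2.
\end{equation}
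Now $(\lambda/V)^2=(Z/V)R^{|S\setminus I|}$, so \eqref{eq:tail} for the exponent $a$ yields
\[
\int b(\beta)^i\rd\beta\ll(\lambda/V)^iR^C(V/Z)^a\qquad(i=1,2).
\]

The sum $\sum_vE_v$ has $\ll X^2V^{1-k}$ terms $(v,x,x')$. The frequency of such a term is the non-zero integer
\[
n=h\cdot\frac{x^k-x'^k}{x-x'},\qquad h=\frac{x-x'}{v^k}.
\]
The second factor is divisible by $x^2+xx'+x'^2$ if $k=3$, and by $x^2+x'^2$ if $4\mid k$. Given $n$, the divisor bound leaves $O(R^\varepsilon)$ choices for $h$ and for the value of this quadratic form. Each leaves $O(R^\varepsilon)$ choices for $(x,x')$, and then $v$ is determined. Hence $\|\sum_vE_v\|_2^2\ll R^\varepsilon X^2V^{1-k}$.

Inserting these bounds in \eqref{eq:step}, and using \eqref{eq:balance}, we obtain
\[
\meas\Omega\ll R^{C+\varepsilon}Z^{-1}\Big((V/Z)^a+V^{-(k+1)/2}(V/Z)^{a/2}\Big)\ll R^{C'}Z^{-a'}.\qedhere
\]
\end{proof}

We also need some known even moments. Call $\lambda_s$ permissible for $k$ if, for every $\varepsilon>0$, there is $\gamma>0$ such that the equation
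\[
u_1^k+\dots+u_s^k=u_{s+1}^k+\dots+u_{2s}^k
\]
has $O(Q^{\lambda_s+\varepsilon})$ solutions in positive integers $u_i\le Q$ free of prime factors exceeding $Q^\gamma$. The following exponents are permissible. The decimals are the published values rounded up.
\begin{itemize}
\item For $k=3$: $\lambda_3=13/4$, by Vaughan \cite{V89}.
\item For $k=4$: $\lambda_4=4.6$ and $\lambda_5=6.22$, by Br\"udern and Wooley \cite{BW00}.
\item For $k=7$: $\lambda_6=7.05$. For $k=8$: $\lambda_5=5.53$ and $\lambda_7=8.35$. These follow from the tables of Vaughan and Wooley \cite{VW}; see also \cite{Ford}.
\end{itemize}

\begin{lem}\label{lem:pairs}
If $J$ is large in terms of $\eta$, then $\int|f|^{2s}\ll Q^{s+\delta}N^\eta$ for the following pairs $(s,\delta)$:
\begin{align*}
k=3&:\ (23/9,\,0),\ (3,\,1/4);& k=4&:\ (7/2,\,0.36),\ (4,\,0.6),\ (5,\,1.22);\\
k=7&:\ (6,\,1.05);& k=8&:\ (23/5,\,0.39),\ (7,\,1.35).
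\end{align*}
Each of these pairs satisfies $(2s-1)m\ge1/6$.
\end{lem}

\begin{proof}
The pairs with integer $s$ follow by orthogonality from the exponents above, since the variable in $f$ has no prime factor exceeding $Q^{1/J}$. We have $23/9<a_3$, $11/4<a_4$ and $7/2<a_8$, so Proposition \ref{prop:diag} allows $\delta=0$ at these values of $s$. For $k=4$, H\"older's inequality between $(11/4,0)$ and $(4,0.6)$ gives $(7/2,0.36)$. For $k=8$, H\"older's inequality between $(7/2,0)$ and $(5,0.53)$ gives $(23/5,0.39)$. The last assertion is a direct check, the closest case being $8.2/49>1/6$.
\end{proof}

\subsection{Level sets in the tilted measure}
Define the minor arcs and the tilted measure by
\[
\fm=\{\alpha:\hgt_N(\alpha)>P\},\qquad\mu(\Omega)=\frac1{2P}\int_\Omega|F(\alpha)|^2\rd\alpha.
\]
The total mass of $\mu$ is at most $1$. By \eqref{eq:dirichlet} and Weyl's inequality \cite[Lemma 2.4]{V97},
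\begin{equation}\label{eq:weyl}
F(\alpha)\ll P^{3/4+\varepsilon}\qquad(\alpha\in\fm).
\end{equation}

Let $F_p$ be the part of $F$ with $p\mid x$. Let $p$ range over the union of the four sets $\cP_0$, and call $p$ \emph{bad for $\alpha$} if $|F_p(\alpha)|>|F(\alpha)|/2$. Let $\fB$ be the set of $\alpha$ with more than $N^\eta$ bad primes. If $K$ is a trigonometric polynomial with non-negative coefficients, then
\begin{equation}\label{eq:bad}
\int_{\fB}|FK|^2\le4N^{-\eta}\sum_p\int|F_pK|^2\ll N^{-\eta}\int|FK|^2.
\end{equation}
The last step follows from orthogonality, because each $x\le2P$ is divisible by only $O(1)$ of these primes.

Now fix $k$, and put $X=N/M^k=P^2H$. Let $E=\sum_{p\in\cP_0}E_p$, where $E_p$ is as in Lemma \ref{lem:fibre} with $l=3$ and $\cX=(P_0,2P]\cap\mathbb Z$. The following bound is proved in Appendix \ref{app:diff}.

\begin{lem}\label{lem:E}
If $\hgt_X(\beta)\ge H$, then $E(\beta)\ll N^\eta PM\big(1+P/\hgt_X(\beta)\big)^{1/2}$.
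\end{lem}

To a pair $(s,\delta)$ from Lemma \ref{lem:pairs} we attach three linear functions of $\tau$:
\begin{equation}\label{eq:lines}
\ell_1=m+\frac{\tau+\delta\kappa}{s},\qquad
\ell_2=m+\frac{4\tau+3\delta\kappa-\theta}{3s+\nu},\qquad
\ell_3=m+\frac{2\tau+(\delta+\nu)\kappa-\theta-\frac13}{s+\nu}.
\end{equation}

\begin{prop}\label{prop:level}
Let $\Omega\subset\fm\setminus\fB$ satisfy $\mu(\Omega)=N^{-\tau}$, and suppose that $|g_k|^2\ge YN^w$ on $\Omega$. Then
\[
w\le\max(\ell_1,\ell_2,\ell_3)+O(\eta),
\]
where a different pair $(s_i,\delta_i)$ may be used for each $\ell_i$.
\end{prop}

\begin{proof}
Put $Z=N^{w-m}$, $\lambda^2=YN^w=M^2QZ$ and $A_i=Q^{\delta_i}Z^{-s_i}$. It suffices to prove that
\begin{equation}\label{eq:three}
\mu(\Omega)\ll N^{O(\eta)}\Big(A_1+A_2^{3/4}\Big(\frac1{HZ^\nu}\Big)^{1/4}+A_3^{1/2}\Big(\frac{Q^\nu}{PHZ^\nu}\Big)^{1/2}\Big).
\end{equation}
Indeed, if the $i$th term is the largest, then taking logarithms gives $w\le\ell_i+O(\eta)$.

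On $\Omega$ we have $\sum_{p\in\cP_0}|f(p^k\alpha)|\ge\lambda$. Let $\Omega_1$ be the subset on which the bad primes contribute at least $\lambda/2$ to this sum. There, some $p$ has $|f(p^k\alpha)|\ge\lambda N^{-\eta}/2$. By \eqref{eq:weyl}, a union bound and Lemma \ref{lem:pairs},
\[
\mu(\Omega_1)\ll N^{O(\eta)}P^{1/2}M^{1-2s_1}A_1\le N^{O(\eta)}A_1,
\]
since $(2s_1-1)m\ge1/6$.

Let $\Omega_2=\Omega\setminus\Omega_1$ and $\lambda_0=\lambda/(4M)$. For $\alpha\in\fm$ and $p\in\cP_0$, we have $P<\hgt_N(\alpha)\le M^k\hgt_X(p^k\alpha)$, so that $\hgt_X(p^k\alpha)>H$. Put $b(\beta)=|f(\beta)|$ if $|f(\beta)|\ge\lambda_0$ and $\hgt_X(\beta)>H$, and $b(\beta)=0$ otherwise. On $\Omega_2$, the sum of $b(p^k\alpha)$ over the primes that are not bad is at least $\lambda/4$. For each of these primes, $|F|\le2|F-F_p|$. Lemmas \ref{lem:fibre} and \ref{lem:E} now give
\begin{equation}\label{eq:omega2}
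\mu(\Omega_2)\ll\frac1{P\lambda}\sum_{p\in\cP_0}\int|F-F_p|^2\,b(p^k\alpha)\rd\alpha\ll\frac{N^\eta}{\lambda_0}\int\Big(1+\frac P{\hgt_X(\beta)}\Big)^{1/2}b(\beta)\rd\beta.
\end{equation}

As $\lambda_0^2\asymp QZ$, Lemma \ref{lem:pairs} shows that
\begin{equation}\label{eq:meas1}
\meas\{|f|\ge2^j\lambda_0\}\ll4^{-j}N^\eta A_i\qquad(j\ge0,\ i=1,2,3).
\end{equation}
Hence the region $\hgt_X(\beta)>P$ contributes $\ll N^{2\eta}A_1$ to \eqref{eq:omega2}.

For the rest we use the pruning argument of \cite{Br88b}. Write $|f|^{2\nu}=\sum_n\psi(n)e(n\beta)$. Then $\psi\ge0$, $\sum_n\psi(n)\le Q^{2\nu}$ and $\psi(0)\ll Q^{\nu+\varepsilon}$, since $\nu\le2$. The integral of $e(n\beta)$ over the set $\|q\beta\|\le T/X$ vanishes unless $q\mid n$, and has modulus at most $2T/X$. Summing over $q\le T$ gives
\[
\int_{\hgt_X(\beta)\le T}|f|^{2\nu}\rd\beta\ll N^\varepsilon\,\frac TX\big(TQ^\nu+Q^{2\nu}\big),
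\]
and therefore
\begin{equation}\label{eq:meas2}
\meas\{|f|\ge2^j\lambda_0,\ \hgt_X\le T\}\ll4^{-j}N^\varepsilon\,\frac{T^2+TQ^\nu}{XZ^\nu}.
\end{equation}
Combine \eqref{eq:meas1} with \eqref{eq:meas2} and sum over $j$. For $T\le P$, the region $T/2<\hgt_X(\beta)\le T$ contributes to \eqref{eq:omega2} an amount
\[
\ll N^{2\eta}\Big(\frac PT\Big)^{1/2}\bigg(A_2^{3/4}\Big(\frac{T^2}{XZ^\nu}\Big)^{1/4}+A_3^{1/2}\Big(\frac{TQ^\nu}{XZ^\nu}\Big)^{1/2}\bigg).
\]
This is independent of $T$. Since $X=P^2H$, summing over $O(L)$ dyadic values of $T$ proves \eqref{eq:three}.
\end{proof}

Table \ref{tab} lists the functions \eqref{eq:lines} that we use.

\begin{table}[ht]
\[
\begin{array}{cclll}
\toprule
k&(s,\delta)&\ell_1&\ell_2&\ell_3\\
\midrule
3&(23/9,\,0)&1/21+9\tau/23&1/39+6\tau/13&-13/672+9\tau/16\\
3&(3,\,1/4)&&1/20+2\tau/5&1/168+\tau/2\\
4&(7/2,\,0.36)&0.0590+2\tau/7&&\\
4&(4,\,0.6)&&0.0512+2\tau/7&0.0430+\tau/3\\
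4&(5,\,1.22)&&&0.0610+2\tau/7\\
7&(6,\,1.05)&0.0434+\tau/6&0.0324+\tau/5&0.0044+\tau/4\\
8&(23/5,\,0.39)&0.0293+5\tau/23&0.0174+20\tau/79&-0.0179+10\tau/33\\
8&(7,\,1.35)&0.0406+\tau/7&0.0315+4\tau/23&0.0035+2\tau/9\\
\bottomrule
\end{array}
\]
\caption{The functions \eqref{eq:lines}, with decimal constants rounded up.}\label{tab}
\end{table}

\subsection{Estimating the mean square}
The arcs of height at most $P$ are handled by the next lemma, which is proved in Appendix \ref{app:major}.

\begin{lem}\label{lem:prune}
Let $1\le T\le P$. Then
\begin{equation}\label{eq:prune}
\int_{\hgt_N(\alpha)\le T}|Fg_3|^2\rd\alpha\ll PT^\varepsilon.
\end{equation}
Moreover, there is an absolute constant $c_0>0$ such that $g_k(\alpha)\ll YLT^{-c_0}$ whenever $\hgt_N(\alpha)\ge T/2$.
\end{lem}

We need one more bound for the cubic sum. In the setting of Proposition \ref{prop:level} with $k=3$, Table \ref{tab} gives, for every $\tau\ge0$,
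\begin{equation}\label{eq:cubic1}
w\le\max\Big(\frac1{20}+\frac{2\tau}5,\ \frac1{168}+\frac\tau2\Big)+O(\eta).
\end{equation}

\begin{lem}\label{lem:sixth}
We have $\int|g_3|^6\ll P^3N^{1/12+O(\eta)}$. Consequently, in the setting of Proposition \ref{prop:level} with $k=3$,
\begin{equation}\label{eq:cubic2}
w\le\frac1{12}+\frac\tau3+O(\eta).
\end{equation}
\end{lem}

\begin{proof}
Every term of $g_3$ is a term of $F$, so orthogonality gives $\int|g_3|^6\le\mathcal I$, where $\mathcal I=\int|F|^2|g_3|^4$. The complement of $\fm$ contributes $\ll P^{3+\varepsilon}$ to $\mathcal I$ by \eqref{eq:prune}. The set $\fB$ contributes $\ll N^{-\eta}\mathcal I$ by \eqref{eq:bad}, and the set where $|g_3|\le1$ contributes $O(P)$.

Divide the rest into $O(L)$ sets $\Omega$ on which $PN^w\le|g_3|^2<2PN^w$. If $\mu(\Omega)=N^{-\tau}$, then $\Omega$ contributes $\ll P^3N^{2w-\tau}$. Hua's bound $\int|Fg_3|^2\ll P^{2+\varepsilon}$ gives $w\le\tau+O(\eta)$, so $2w-\tau\le1/12+O(\eta)$ when $\tau\le1/12$. When $\tau\ge1/12$, the same inequality follows from \eqref{eq:cubic1}. This proves the first claim. Together with \eqref{eq:weyl}, it gives $N^{-\tau}\ll P^{1/2}N^{1/12-3w+O(\eta)}$, which is \eqref{eq:cubic2}.
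\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:minor}]
We begin with $\fm\setminus\fB$. The points at which some $|g_{k_i}|\le N^{-1}$ contribute $O(1)$. Divide the remaining points into $O(L^3)$ sets $\Omega$ on which
\[
N^{1/k_i+w_i}\le|g_{k_i}|^2<2N^{1/k_i+w_i}\qquad(i=1,2,3).
\]
Discard the null sets, and write $\mu(\Omega)=N^{-\tau}$, so that $\tau\ge0$. Then
\[
\int_\Omega|FG|^2\ll N^{\sigma+\Delta},\qquad\Delta=w_1+w_2+w_3-\tau.
\]
We claim that
\begin{equation}\label{eq:claim}
\Delta\le\sigma-1-\frac1{2500}+O(\eta).
\end{equation}
Write $w^{(k)}$ for any $w_i$ with $k_i=k$. We omit the terms $O(\eta)$ below.

\smallskip
\emph{The range $0\le\tau\le0.3$.} Use Proposition \ref{prop:level} with the first row of Table \ref{tab} for each of $k=3,7,8$, and with the first two rows for $k=4$. Comparing the linear functions at $\tau=0$ and $\tau=0.3$ gives
\[
w^{(3)}\le\frac1{21}+\frac{9\tau}{23},\quad
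w^{(4)}\le0.059+\frac{2\tau}7,\quad
w^{(7)}\le0.046+\frac{4\tau}{23},\quad
w^{(8)}\le0.0293+\frac{5\tau}{23}.
\]
For each of our three triples, the slopes sum to at most $1$. Hence $\Delta$ is at most $0.1657$, $0.1413$ and $0.1246$ respectively. These are to be compared with $1/6$, $1/7$ and $1/8$, and so \eqref{eq:claim} holds.

\smallskip
\emph{The range $\tau\ge0.3$.} Here
\begin{equation}\label{eq:cubic3}
w^{(3)}\le0.0465+\frac{19\tau}{46}.
\end{equation}
Indeed, the right side exceeds $1/20+2\tau/5$ for $\tau\ge0.3$. It also exceeds the smaller of $1/168+\tau/2$ and $1/12+\tau/3$, because its slope lies between theirs and it passes above their common point $(13/28,5/21)$. So \eqref{eq:cubic3} follows from \eqref{eq:cubic1} and \eqref{eq:cubic2}.

For the triple $(3,4,4)$, taking $\ell_3$ from the pair $(5,1.22)$ gives $w^{(4)}\le0.061+2\tau/7$. Thus
\[
\Delta\le0.1685-\frac{5\tau}{322}\le0.164.
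\]

For the triples $(3,3,k)$, suppose first that $\tau\le0.51$. Use the row for $k=7$ and the last row for $k=8$. Comparing at $\tau=0.3$ and $\tau=0.51$ gives
\[
w^{(7)}\le0.046+\frac{4\tau}{23},\qquad w^{(8)}\le0.0315+\frac{4\tau}{23}.
\]
With \eqref{eq:cubic3}, this shows that $\Delta\le0.139$ if $k=7$, and $\Delta\le0.1245$ if $k=8$. If $\tau\ge0.51$, then \eqref{eq:cubic2} and the trivial bound $w^{(k)}\le1/k$ give
\[
\Delta\le\frac1k+\frac16-\frac\tau3\le\frac1k-\frac1{300}.
\]
This proves \eqref{eq:claim} in all cases.

\smallskip
Now fix $\eta$ so small that \eqref{eq:claim} implies $\int_{\fm\setminus\fB}|FG|^2\ll N^{2\sigma-1-\eta}$. For $1\le T\le P$, apply \eqref{eq:prune} to $Fg_{k_1}$, the trivial bound to $g_{k_2}$, and the second part of Lemma \ref{lem:prune} to $g_{k_3}$. This gives
\begin{equation}\label{eq:dyadic}
\int_{T/2\le\hgt_N(\alpha)\le T}|FG|^2\ll N^{2\sigma-1}L^2T^{-c_0}.
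\end{equation}
Hence the complement of $\fB$ contributes $\ll N^{2\sigma-1}L^2$ to $\int|FG|^2$. By \eqref{eq:bad}, the set $\fB$ contributes $\ll N^{2\sigma-1-\eta}L^2$, and therefore so does $\fm$. Summing \eqref{eq:dyadic} over dyadic $T$ between $W$ and $P$ completes the proof.
\end{proof}

\begin{rem}
These estimates do not reach the next cases, which have exponents $(3,3,3,9)$ and $(3,3,4,5)$.
\end{rem}

\appendix
\section{The differenced exponential sum}\label{app:diff}
The argument is an adaptation of Vaughan's \cite{V86,V89} to the modulus $p^k$. We use the following case of Baker's form of Weyl's inequality \cite[Theorem 5.1]{Baker}. Let $U$ be large in terms of $\varepsilon$. If
\[
\Big|\sum_{h\le U}e(\xi h^3+\xi'h)\Big|\ge\frac UD\ge U^{3/4+\varepsilon},
\]
then there is a positive integer $r\le D^3U^\varepsilon$ with $\|r\xi\|\le D^3U^{\varepsilon-3}$.

\begin{proof}[Proof of Lemma \ref{lem:E}]
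Write $T=\hgt_X(\beta)$. By symmetry it suffices to treat the terms with $x>x'$. Put $x-x'=hp^k$ and $x+x'=z$. The frequency is then $h(3z^2+h^2p^{2k})/4$, and the conditions are
\[
h\ge1,\qquad hp^k\le2P-P_0,\qquad z\equiv h\ (\mathrm{mod}\ 2),\qquad2P_0+hp^k<z\le4P-hp^k.
\]
In particular, $h\le2^{k+1}H$.

On the integers $|n|\le10P$, the indicator function of $n>0$ agrees with a finite Fourier series whose coefficients have $\ell^1$-norm $O(L)$. We use this to remove the two inequalities for $z$, and apply Cauchy--Schwarz in $h$. This gives $E(\beta)\ll L(\Sigma_1\Sigma_2)^{1/2}$ where, for some real $\gamma$ and $\gamma'$,
\begin{align*}
\Sigma_1&=\sum_{h\le2^{k+1}H}\Big|\sum_{\substack{1\le z\le4P\\ z\equiv h\ (\mathrm{mod}\ 2)}}e\big(\tfrac34\beta hz^2+\gamma z\big)\Big|^2,\\
\Sigma_2&=\sum_{h\ge1}\Big|\sum_{\substack{p\in\cP_0\\ hp^k\le2P-P_0}}e\big(\tfrac14\beta h^3p^{2k}+\gamma'hp^k\big)\Big|^2.
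\end{align*}
Expanding the square, and using the divisor bound and \eqref{eq:min}, we find that
\begin{equation}\label{eq:sigma1}
\Sigma_1\ll HP+\sum_{h\le2^{k+1}H}\ \sum_{1\le l\le2P}\min\big(P,\|6hl\beta\|^{-1}\big)\ll N^\varepsilon HP\Big(1+\frac PT\Big).
\end{equation}

Next, expand $\Sigma_2$. The diagonal contributes $O(HM)$. A pair $p\ne p'$ contributes a sum
\[
\sum_{h\le U}e(\beta dh^3+\xi'h),\qquad U\asymp H,\qquad d=\tfrac14(p^{2k}-p'^{2k})\in\mathbb Z.
\]
Call the pair \emph{large} if this sum has modulus greater than $N^\eta H/M$. We claim that there are $O(MN^\varepsilon)$ large pairs.

Since $M\le H^{1/4}$, Baker's theorem attaches to each large pair integers $r,b$ with
\[
1\le r\le M^3N^{-2\eta},\qquad|rd\beta-b|\le M^3H^{-3}N^{-2\eta}.
\]
If $(d,r,b)$ and $(d_1,r_1,b_1)$ come from two large pairs, then \eqref{eq:sizes} gives
\[
|br_1d_1-b_1rd|\le2M^{2k+6}H^{-3}N^{-4\eta}<1.
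\]
So the fraction $b/(rd)$ is the same for all large pairs. Write it as $a/q$ in lowest terms.

For a large pair, put $t=(q,d)$. As $q\mid rd$, we have $q\le rt\le tM^3$ and $|q\beta-a|\le tM^3H^{-3}/|d|$. Now $X=H^3M^{2k}$, $|d|\gg M^{2k-1}|p-p'|$ and $|p-p'|\le M$. Therefore
\[
M^4\le H\le T\le q+X|q\beta-a|\ll\frac{tM^4}{|p-p'|},
\]
and so $|p-p'|\ll t$. Moreover $(t,p)=1$ and $p'^{2k}\equiv p^{2k}\pmod t$. Given $p$ and the divisor $t$ of $q$, this places $p'$ in $O(N^\varepsilon)$ classes modulo $t$, and so leaves $O(N^\varepsilon)$ choices for $p'$. The claim follows.

We conclude that $\Sigma_2\ll N^\eta HM$. With \eqref{eq:sigma1}, this gives
\[
E(\beta)\ll N^\eta H(PM)^{1/2}(1+P/T)^{1/2}.
\]
Finally, $H\le(PM)^{1/2}$ because $P\le M^{2k+1}$.
\end{proof}

\section{Estimates on the major arcs}\label{app:major}
The arguments here are standard; compare \cite{BW01}. Put
\[
S(q,a)=\sum_{x=1}^qe\Big(\frac{ax^3}q\Big),\qquad S_k^*(q,a)=\sum_{\substack{x=1\\(x,q)=1}}^qe\Big(\frac{ax^k}q\Big),\qquad v(\beta)=\int_{P_0}^{2P}e(\beta x^3)\rd x.
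\]
Let $\rho(q)$ be the largest integer whose cube divides $q$. For $(a,q)=1$, Theorem 4.1 and Lemmas 4.3--4.5 of \cite{V97} give
\begin{equation}\label{eq:Fmajor}
F\Big(\frac aq+\beta\Big)=\frac{S(q,a)}qv(\beta)+O\big(q^{1/2+\varepsilon}(1+N|\beta|)^{1/2}\big),\qquad|S(q,a)|^2\ll q^{1+\varepsilon}\rho(q).
\end{equation}
Integration by parts gives $v(\beta)\ll P/(1+N|\beta|)$.

\begin{proof}[Proof of Lemma \ref{lem:prune}]
If $\hgt_N(\alpha)\le T$, then $\alpha=a/q+\beta$ with $(a,q)=1$ and $q(1+N|\beta|)\le T\le P$. By \eqref{eq:Fmajor},
\[
|F(\alpha)|^2\ll\frac{P^2q^{\varepsilon-1}\rho(q)}{1+N|\beta|}.
\]
By orthogonality, uniformly in $\beta$,
\[
\sum_{a=1}^q\Big|g_3\Big(\frac aq+\beta\Big)\Big|^2\le q\,\#\{y,y'\le P:q\mid y^3-y'^3\}\ll\frac{P^2}{q^2}\sum_{a=1}^q|S(q,a)|^2\ll P^2q^\varepsilon\rho(q).
\]
In the last step we grouped the $a$ according to $(a,q)$. Thus the integral in \eqref{eq:prune} is
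\[
\ll\frac{P^4}N\,T^\varepsilon\sum_{q\le T}\frac{\rho(q)^2}q\le PT^\varepsilon\sum_{r^3u\le T}\frac1{ru}\ll PT^{2\varepsilon}.
\]

For the second part, put $t=2^k$. Recall from \cite[Chapter 2]{V97} that the $2t$-th moment of $\sum_{x\le U}e(\alpha x^k)$ is $O(U^{2t-k})$. Write $f^t=\sum_nr(n)e(n\alpha)$. By H\"older's inequality, there are $\epsilon_p$ of modulus $1$ such that
\[
|g_k(\alpha)|^t\le M^{t-1}\sum_nr(n)\Big|\sum_{p\in\cP_0}\epsilon_pe(\alpha np^k)\Big|.
\]
Since $\sum_nr(n)\le Q^t$, a second application gives
\[
|g_k(\alpha)|^{t^2}\le Y^{t(t-1)}\Big|\sum_{n\le tQ^k}\ \sum_{l\le tM^k}a_nb_le(\alpha nl)\Big|,
\]
where $\sum|a_n|^2\ll Q^{2t-k}$ and $\sum|b_l|^2\ll M^{2t-k}$. By Cauchy--Schwarz and \eqref{eq:min}, the double sum is
\[
\ll Y^tL^{1/2}\big(\hgt_N(\alpha)^{-1}+M^{-k}+Q^{-k}\big)^{1/2}.
\]
Both $M^k$ and $Q^k$ are at least $N^{1/7}\ge T^{3/7}$, and the claim follows.
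\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:major}]
Let $q\le W$, $(a,q)=1$ and $|\beta|\le W/N$. The variable in $g_k$ is coprime to $q$. The Siegel--Walfisz theorem and partial summation, applied to the prime in $\cP_0$, give
\[
g_k\Big(\frac aq+\beta\Big)=\frac{S_k^*(q,a)}{\varphi(q)}g_k(\beta)+O(YL^{-A'})
\]
for every fixed $A'$. With \eqref{eq:Fmajor}, the integral over $\fM$ is therefore
\[
\mathfrak J(n)\sum_{q\le W}A(q,n)+O(N^{\sigma-1}W^3L^{-A'}),
\]
where
\[
A(q,n)=\sum_{\substack{a=1\\(a,q)=1}}^q\frac{S(q,a)}q\prod_{i=1}^3\frac{S_{k_i}^*(q,a)}{\varphi(q)}\,e\Big(-\frac{an}q\Big),\qquad
\mathfrak J(n)=\int_{-W/N}^{W/N}v(\beta)G(\beta)e(-n\beta)\rd\beta.
\]

\emph{The singular integral.} For $2N\le u\le6N$, Fourier inversion and two integrations by parts in $v$ give
\[
\int_{-W/N}^{W/N}v(\beta)e(-u\beta)\rd\beta=\tfrac13u^{-2/3}+O(N^{-2/3}W^{-1}),
\]
since $u$ is at distance $\gg N$ from $P_0^3$ and from $8N$. The frequencies of $G$ lie in $[0,N]$. Hence $\mathfrak J(n)\asymp N^{-2/3}G(0)\gg N^{\sigma-1}L^{-3J-3}$.

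\emph{The singular series.} The function $A(q,n)$ is multiplicative in $q$. For $p\nmid a$, the sum $S_3^*(p^j,a)$ vanishes if $p\ne3$ and $j\ge2$, or if $p=3$ and $j\ge3$. As $k_1=3$, the same is true of $A(p^j,n)$. For prime $q=p$, each of the four complete sums is a combination of $O(1)$ characters of $a$ with coefficients $O(\sqrt p)$. Evaluating the sum over $a$ as a Gauss sum gives
\begin{equation}\label{eq:Ap}
A(p,n)\ll p^{-3/2}(p,n)^{1/2}.
\end{equation}
Hence $\sum_qq^{1/4}|A(q,n)|\ll d(n)$, and
\[
\sum_{q\le W}A(q,n)=\prod_p\chi_p+O\big(W^{-1/4}d(n)\big),\qquad\chi_p=\sum_{j\ge0}A(p^j,n).
\]
Put $p^*=p$ for $p\ne3$, and $p^*=9$ for $p=3$. By orthogonality, $\varphi(p^*)^3\chi_p$ counts the solutions of
\[
x^3+y_1^{k_1}+y_2^{k_2}+y_3^{k_3}\equiv n\pmod{p^*},\qquad p\nmid y_1y_2y_3.
\]

We check that a solution always exists. If $p\equiv2\pmod3$, then $x^3$ takes every value. If $p=3$, then $x^3$ takes every value modulo $3$, and $y_3^{k_3}$ takes each of the values $1,4,7$ modulo $9$, since $3\nmid k_3$.

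Let $p\equiv1\pmod3$. The number $e$ of non-zero $k_3$th powers modulo $p$ is a multiple of $3$. For the triples $(3,3,k)$, the Cauchy--Davenport theorem shows that at least $\min(p,p+e-3)=p$ residues are represented. For $(3,4,4)$, it gives at least $\min(p,(2p+1)/3+2e-3)$ residues, and this equals $p$ unless $p=13$. Modulo $13$, the sums $x^3+y_1^3$ with $13\nmid y_1$ already cover every residue.

Thus $\chi_p\ge\varphi(p^*)^{-3}$ for all $p$, and \eqref{eq:Ap} gives $\prod_p\chi_p\gg1/d(n)$. If $d(n)\le L^{B+1}$ and $A$ is large, then $\sum_{q\le W}A(q,n)\gg L^{-B-1}$. Taking $A'$ large completes the proof.
\end{proof}

\begin{thebibliography}{BW01}

\bibitem[Bak86]{Baker} R. C. Baker, \emph{Diophantine Inequalities}, Oxford University Press, 1986.

\bibitem[Br\"u88a]{Br88} J. Br\"udern, On Waring's problem for cubes and biquadrates, \emph{J. London Math. Soc.} (2) 37 (1988), 25--42.

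\bibitem[Br\"u88b]{Br88b} J. Br\"udern, A problem in additive number theory, \emph{Math. Proc. Cambridge Philos. Soc.} 103 (1988), 27--33.

\bibitem[BW00]{BW00} J. Br\"udern and T. D. Wooley, On Waring's problem: two cubes and seven biquadrates, \emph{Tsukuba J. Math.} 24 (2000), 387--417.

\bibitem[BW01]{BW01} J. Br\"udern and T. D. Wooley, On Waring's problem: three cubes and a sixth power, \emph{Nagoya Math. J.} 163 (2001), 13--53.

\bibitem[CD26]{CD} S. Chow and R. Dietmann, A linear bound in Waring's problem, arXiv:2611.29821.

\bibitem[Dav39]{Dav} H. Davenport, On Waring's problem for cubes, \emph{Acta Math.} 71 (1939), 123--143.

\bibitem[DH37]{DH} H. Davenport and H. Heilbronn, On Waring's problem: two cubes and one square, \emph{Proc. London Math. Soc.} (2) 43 (1937), 73--104.

\bibitem[For96]{Ford} K. Ford, The representation of numbers as sums of unlike powers, II, \emph{J. Amer. Math. Soc.} 9 (1996), 919--940.

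\bibitem[Lu93]{Lu} M. G. Lu, On Waring's problem for cubes and fifth power, \emph{Sci. China Ser. A} 36 (1993), 641--662.

\bibitem[Rot49]{Roth} K. F. Roth, Proof that almost all positive integers are sums of a square, a positive cube and a fourth power, \emph{J. London Math. Soc.} 24 (1949), 4--13.

\bibitem[Sou09]{Sound} K. Soundararajan, Moments of the Riemann zeta function, \emph{Ann. of Math.} (2) 170 (2009), 981--993.

\bibitem[Vau80]{V80} R. C. Vaughan, A ternary additive problem, \emph{Proc. London Math. Soc.} (3) 41 (1980), 516--532.

\bibitem[Vau86]{V86} R. C. Vaughan, On Waring's problem for cubes, \emph{J. Reine Angew. Math.} 365 (1986), 122--170.

\bibitem[Vau89]{V89} R. C. Vaughan, A new iterative method in Waring's problem, \emph{Acta Math.} 162 (1989), 1--71.

\bibitem[Vau97]{V97} R. C. Vaughan, \emph{The Hardy--Littlewood Method}, second edition, Cambridge University Press, 1997.

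\bibitem[VW95]{VW} R. C. Vaughan and T. D. Wooley, Further improvements in Waring's problem, \emph{Acta Math.} 174 (1995), 147--240.

\bibitem[Woo95]{W95} T. D. Wooley, Breaking classical convexity in Waring's problem: sums of cubes and quasi-diagonal behaviour, \emph{Invent. Math.} 122 (1995), 421--451.

\bibitem[Woo15]{W15} T. D. Wooley, Sums of three cubes, II, \emph{Acta Arith.} 170 (2015), 73--100.

\end{thebibliography}

\end{document}
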